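# Unbounded Sobolev orbits are generic for the defocusing cubic NLS on $\mathbb T^2$ at low regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s<1/4$. We prove that for a dense $G_\delta$ set of data in $H^s(\mathbb T^2)$, the solution of the defocusing cubic Schrödinger equation is unbounded in $H^s$. In particular, long-time strong instability holds near every solution, of any size. This completes Hani's program in this range of $s$.

## 1. Introduction

Consider
$$(i\partial_t+\Delta)u=|u|^2u,\qquad x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2. \tag{1}$$
This equation is globally well posed in $H^s$, with continuous dependence on the data, for every $s>0$ ([B1], [HK, Theorem 1.1]). Mass and energy bound the $L^2$ and $H^1$ norms.

Bourgain [B2] asked whether higher Sobolev norms can be unbounded, and [CKSTT] also raised the question of whether such growth is generic. Hani [H] stated the expectation that unbounded orbits exist and are abundant for all $s>0$, $s\ne1$. He observed that genericity would follow from *long-time strong instability* near a dense set of data. This means that arbitrarily small perturbations of the datum reach arbitrarily large norm.

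**Best previous results.**

* Long-time strong instability holds near $0$ [CKSTT, GK]. For $0<s<1$ it holds near plane waves [H] and near certain small finite-gap tori [GHHMP]. These families are nowhere dense.
* Chen [C] recently answered Bourgain's existence question. For each $s>1$ he constructs solutions with $\|u(t)\|_{H^s}\to\infty$, with small data or, for $s\ge2$, with data near any plane wave. They are built on special one-dimensional solutions.
* Generic unboundedness is known for some other equations, such as the integrable Szegő equation [GG].

To my knowledge, unbounded orbits of (1) were not known to be dense in $H^s$ for any $s$, and no unbounded orbit was known for any $s<1$.

**Theorem 1.** Let $0<s<1/4$. The set of $u_0\in H^s(\mathbb T^2)$ whose solution satisfies $\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty$ is a dense $G_\delta$.

**Theorem 2.** Let $0<s<1/4$, $u_0\in H^s(\mathbb T^2)$ and $\delta,M>0$. There is a smooth solution $u$ of (1) with
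$$\|u(0)-u_0\|_{H^s}<\delta,\qquad \sup_{t\ge0}\|u(t)\|_{H^s}>M.$$

Theorem 1 follows from Theorem 2 by Baire's theorem, since the sets $\{u_0:\sup_{t\ge0}\|u(t)\|_{H^s}>M\}$ are open. The unbounded solutions necessarily have infinite energy. Genericity for $s\ge1/4$, $s\neq1$, is not proved here.

**Method.** We adapt the central idea of Ionescu and Pausader [IP]. A profile at frequency $N\to\infty$ follows a limiting equation independent of $N$, and it decouples from the rest of the solution because near-resonant interactions are sparse (the Schur test in [IP, Lemma 7.1]). They use this to transfer a bound from the limiting equation to the torus. We use it to transfer growth, over times of order $N^{2s}$. Two further ingredients are needed.

1. Each mode of the limiting equation is spread over almost $N$ frequencies, as a Gaussian on a random high-rank progression of Gaussian integers. These *thick modes* interact with each other at full strength, but only weakly with any low-frequency field.
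2. The background solution may be chaotic, so we do not track it. We control only its energy, by a relative energy argument of the kind used in weak–strong uniqueness.

Cascades along rectangles come from [CKSTT], and a tree of right triangles driven by a low-frequency wave also appears in [C]. Gaussians solve the continuous resonant equation [FGH]. Lattice Gaussians and multiprogressions are used for other purposes in [HK].

**Notation.** We identify $\mathbb Z^2$ with $\mathbb Z[i]$, write $\xi\cdot\xi'=\operatorname{Re}(\xi\overline{\xi'})$, and give $\mathbb T^2$ measure one. Put
$$\beta=\tfrac s{100},\quad b=\tfrac12+\beta,\quad b'=\tfrac12-2\beta,\quad \sigma=\min(\tfrac s4,\tfrac14-s),\quad \vartheta=\tfrac{1/4-s}{1-s}.$$
Let $\eta>0$ be sufficiently small in terms of $s$. The constant in $N^{O(\eta)}$ is always absolute. Set
$$k=\lceil 20/\eta\rceil,\quad r=\lceil100k^2/\eta\rceil,\quad \kappa=2^{1-r},\quad A=\kappa^{-1}\sum_{\gamma\in\Gamma}|\gamma|^{-2r},$$
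where $\Gamma=\{l+im:\ l\ge1,\ m\ne0,\ \gcd(l,m)=1\}$. The integer $N$ is chosen last, and constants in $\lesssim$ do not depend on it.

We use two standard consequences of the divisor bound.

* **(D1)** Any circle contains $O_\varepsilon(L^\varepsilon)$ lattice points of modulus at most $L$.
* **(D2)** The equation $\xi\cdot\xi'=\omega$ has $O_\varepsilon(L^{2+\varepsilon})$ lattice solutions with $|\xi|,|\xi'|\le L$, uniformly in $\omega$.

We also use the following fact.

* **(L)** If $\ell\ne0$ and $\ell'$ are complex linear forms and $\ell\cdot\ell'\equiv0$, then $\ell'=i\lambda\ell$ with $\lambda\in\mathbb R$.

Indeed, independent forms can both take the value $1$. So $\ell'=c\ell$, and then $\operatorname{Re}c=0$.

## 2. The limiting equation

Call a finite set $\Lambda\subset\mathbb Z[i]$ *admissible* if:

* **(A1)** every right triangle in $\Lambda$ is half of a square with all four vertices in $\Lambda$;
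* **(A2)** $\alpha\cdot\alpha'\ne0$ for all $\alpha,\alpha'\in\Lambda$, and $\alpha\cdot(\alpha-\alpha')\ne0$ when $\alpha\neq\alpha'$.

Consider
$$i\dot a_\alpha=F_\alpha(a):=A|a_\alpha|^2a_\alpha+\sum a_{\alpha_1}\bar a_{\alpha_2}a_{\alpha_3},\qquad\alpha\in\Lambda. \tag{2}$$
The sum runs once over each square in $\Lambda$ with vertex $\alpha$, and $\alpha_2$ is the vertex opposite to $\alpha$.

**Lemma 3.** Given $\delta,M>0$, there are an admissible $\Lambda$, a solution of (2), and $\tau_*>0$ such that
$$\sum|\alpha|^{2s}|a_\alpha(0)|^2<\delta^2,\qquad \sum|\alpha|^{2s}|a_\alpha(\tau_*)|^2>M^2.$$

*Proof.* Because of the symmetry $a\mapsto ca(c^2t)$, it suffices to make the ratio of the two sums arbitrarily large.

*Geometry.* Take a binary tree of depth $d$ and a root point $\alpha_\emptyset$. For each internal node $\nu$ choose $m_\nu,h_\nu\in\mathbb C$ and put
$$\alpha_{\nu\pm}=\tfrac12(\alpha_\nu+m_\nu)\pm\tfrac i2(\alpha_\nu-m_\nu).$$
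Let $\Lambda$ consist of the vertices of the squares $(\alpha_\nu,\alpha_{\nu+},m_\nu,\alpha_{\nu-})$ and of the *pump squares* $m_\nu+h_\nu(0,1,1+i,i)$.

View these points as linear forms in the independent variables $\alpha_\emptyset$, $m_\nu-\alpha_\nu$, $h_\nu$, and add the squares one at a time. Each new square consists of an old point $x$ and three new points on $x+\mathbb Cy$, where $y$ is a new variable. By induction, three distinct forms on a complex line belong to one listed square. By (L), no other triple forms a right angle identically.

Hence, for parameters outside a proper real algebraic set, the points are distinct, (A1) holds, and the listed squares are the only squares. We may therefore take $\alpha_\emptyset=1$ and $m_\nu,h_\nu\in\mathbb Q(i)$ arbitrarily small. A generic small rational translation gives (A2). Clearing denominators changes neither (2) nor the ratio of the sums.

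As these small parameters tend to zero, the pump points tend to $0$ and $|\alpha_\nu|\to2^{-j/2}$ for nodes of depth $j$. System (2) does not depend on these parameters.

*Dynamics.* Give all nodes of depth $j$ the amplitude $x_j$. Give their pump squares the amplitudes $Qq_j$, where $q_j\in\mathbb C^4$ and $Q$ is large. In the time $\tau=Qt$, system (2) becomes
$$\begin{aligned} ix_j'&=Q^{-1}A|x_j|^2x_j+\bar q_{j,1}x_{j+1}^2+q_{j-1,1}x_{j-1}\bar x_j,\\ iq_j'&=Q\,\partial_{\bar q}H(q_j)+Q^{-2}x_{j+1}^2\bar x_j\,(1,0,0,0),\end{aligned}$$
with $x_{-1}=x_{d+1}=0$. Here
$$H(q)=\tfrac A2\sum_{l=1}^4 I_l^2+2\Pi\cos\theta,\qquad I_l=|q_l|^2,\qquad q_1\bar q_2q_3\bar q_4=\Pi e^{i\theta}.$$
Note that $\sum|x_j|^2$ is conserved.

Start each pump at $i(1,1,\sqrt A,-\sqrt A)$. The flow of $H$ conserves $J=I_1+I_2$ and $J'=I_3+I_4$. It therefore conserves
$$\begin{aligned}V&=H-\tfrac A4(J^2+J'^2)+\tfrac12JJ'+(J-2)^2+(J'-2A)^2\\ &=\tfrac A4\big[(I_1-I_2)^2+(I_3-I_4)^2\big]+\big[\tfrac12JJ'-2\Pi\big]\\&\qquad+2\Pi(1+\cos\theta)+(J-2)^2+(J'-2A)^2.\end{aligned}$$
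Every term is nonnegative. Near $(I,\theta)=(1,1,A,A,\pi)$, the function $V$ is comparable to the squared distance to that point. Also $|\partial_{\bar q_1}H|\lesssim\sqrt V$ there.

Thus $|V'|\lesssim Q^{-2}\sqrt V$. On bounded $\tau$-intervals this gives $\sqrt V=O(Q^{-2})$, and then $q_{j,1}=i+O(Q^{-1})$. For real initial values, $x$ therefore converges as $Q\to\infty$ to the solution of
$$x_j'=x_{j-1}x_j-x_{j+1}^2,$$
a finite dyadic model of Katz–Pavlović type [KP].

The solution of this model through $(0,\dots,0,1)$ tends to $(1,0,\dots,0)$ as $\tau\to-\infty$. To see this, note that all its derivatives are bounded. The equation $x_0'=-x_1^2$ gives $x_0\ge0$ in the past and $x_1\in L^2$, so $x_1\to0$. If $x_j\to0$, then $x_j'\to0$, and hence $x_{j+1}\to0$.

Choose a sufficiently long piece of this orbit, then $Q$ large, and finally the geometric parameters small. The weighted sum is then as close as we wish to $\sum_j2^{j(1-s)}|x_j|^2$. It goes from at most $2$ to at least $2^{d(1-s)-1}$, and $d$ is arbitrary. ∎

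Fix $\Lambda$, $a$ and $\tau_*$ from now on.

## 3. Thick modes

Put
$$R=N^{(1-3\eta)/(2r)},\qquad Z=\lfloor N^{1-\eta}\rfloor,\qquad P_j=\{p\in\mathbb Z[i]^r:|p|\le jR\}.$$
Then $\#P_4\lesssim N^{1-3\eta}$ and $R^{8k^2}\le N^{\eta/25}$. Given Gaussian integers $z_1,\dots,z_r$ with real and imaginary parts in $[1,Z]$, let $\zeta(p)=\sum z_jp_j$. For large $N$ we have $|\zeta|\le N^{1-\eta/2}$ on $P_4$.

**Lemma 4.** Let $\mathcal F$ be a family of at most $N^{10}$ subsets of $\mathbb Z[i]$. For large $N$ one can choose $z$ so that the following hold.

**(a)** Let $e,e'\in\Lambda-\Lambda$ and $p,p'\in P_4$, with $(e,p)\ne0$. If $(Ne+\zeta(p))\cdot(Ne'+\zeta(p'))=0$, then $(e',p')=i\lambda(e,p)$ with $\lambda\in\mathbb R$. In particular, $\zeta$ is injective on $P_2$.

**(b)** For $Y\in\mathcal F$ we have $\#(\zeta(P_2)\cap Y)\lesssim N^{\eta/10}(1+\#Y/N)$. Every line contains $\lesssim N^{\eta/10}$ points of $\zeta(P_2)$.

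**(c)** Let $y,y'\in\mathbb Z[i]$ have modulus at most $N\log N$, and let $\omega\in\mathbb Z$. Consider the pairs $(p,p')\in P_2^2$ for which $\xi=y+\zeta(p)$ and $\xi'=y'+\zeta(p')$ are nonzero and $\xi\cdot\xi'=\omega$. All but $O(N^\eta)$ of them satisfy
$$\omega=0\quad\text{and}\quad N^{-\eta/10}\le|\xi'|/|\xi|\le N^{\eta/10}.$$

*Proof.* Choose $z$ uniformly at random. Linear independence is always over $\mathbb C$. If $p_1,\dots,p_l$ are independent, then $(\zeta(p_1),\dots,\zeta(p_l))$ takes any given value with probability at most $Z^{-2l}$. This follows by choosing an invertible minor and conditioning on the other $z_j$. Also, a subspace of dimension $l$ contains $O(R^{2l})$ points of $P_4$. We show that each assertion holds with probability $1-o(1)$.

(a) By (D2), the expected number of solutions with $p,p'$ independent is
$$\lesssim N^{2-6\eta}N^{2+\eta}Z^{-4}\lesssim N^{-\eta}.$$
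There are $O(R^{2r+2})$ dependent pairs. For each, the inner product is a polynomial of degree at most two in the real coordinates of $z$. If it vanishes identically, homogeneity and (L) give the conclusion. Otherwise it vanishes with probability at most $2/Z$, and $R^{2r+2}/Z\to0$.

(b) Add to $\mathcal F$ the $O(N^4)$ lines containing two lattice points of the disc $\{|n|\le N\}$. Intersect each set $Y$ with this disc, and split it into at most $1+\#Y/N$ pieces of size at most $N$. The probability that $k$ independent vectors of $P_2$ map into a given piece is
$$\lesssim(N^{1-3\eta}NZ^{-2})^k\lesssim N^{-20}.$$
There are $O(N^{11})$ pieces. So with high probability the preimage of each piece spans a space of dimension less than $k$, and has $O(R^{2k})$ points.

(c) By (D2), the probability that there are $k$ solution pairs whose $2k$ vectors are independent is
$$\lesssim(N^{2-6\eta}N^{2+\eta}Z^{-4})^k\lesssim N^{-20}.$$
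There are $O(N^7)$ relevant triples $(y,y',\omega)$, so we may assume this never happens.

Take a maximal jointly independent family of solution pairs, and let $E$ be its span. Then $\dim E\le2k-2$. There are $O(R^{4k})$ vectors $p\in E\cap P_2$, and for each of them $\zeta(p')$ is confined to a line. By (b), these solutions may be counted as exceptions.

Every other solution has $p\notin E$ and $p'=\lambda p+q$, with $\lambda\in\mathbb C$ and $q\in E$. By Cramer's rule, $\lambda$ and the coordinates of $q$ in the chosen basis are quotients of Gaussian integers of size $O(R^{2k})$, with a common denominator. So there are $O(R^{8k^2})$ possibilities for $(\lambda,q)$.

Fix one of them. Then $\xi'=\lambda\xi+c$ for a constant $c$, and
$$(\operatorname{Re}\lambda)|\xi|^2+c\cdot\xi=\omega.$$
Unless $\operatorname{Re}\lambda=c=\omega=0$, this confines $\xi$ to a circle or a line. By (D1) and (b), that leaves $O(N^{\eta/10})$ solutions. In the remaining case $\omega=0$, and $|\xi'|/|\xi|=|\lambda|$ satisfies $R^{-2k}\lesssim|\lambda|\lesssim R^{2k}$. ∎

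Fix such a $z$. The family $\mathcal F$ does not depend on $z$ and is specified in the proof of Lemma 8.

Let $B=R/\log N$ and $G(p)=G(0)e^{-|p|^2/B^2}$, normalized in $\ell^2(\mathbb Z[i]^r)$. Then
$$G(0)^2\approx B^{-2r}\lesssim N^{-1+4\eta},\qquad\sum_{p\notin P_1}G(p)\lesssim N^{-100}.$$
Define
$$\varphi_\alpha=\sum_{p\in P_1}G(p)e^{i(N\alpha+\zeta(p))\cdot x},\qquad S_\alpha=N\alpha+\zeta(P_1).$$
The sets $S_\alpha$ are disjoint, and $\|\varphi_\alpha\|_2\to1$. Call $f$ *thick* if $|\hat f|\lesssim\sum_\alpha\hat\varphi_\alpha$. For example, $N^{-2}\Delta\varphi_\alpha$ is thick.

Write
$$\mathcal N(f,g,h)=f\bar gh-\langle f,g\rangle h-\langle h,g\rangle f,\qquad T(f_1,f_2,f_3,f_4)=\langle\mathcal N(f_1,f_2,f_3),f_4\rangle.$$
In Fourier variables, $T$ is a sum over parallelograms $n_1-n_2+n_3=n_4$ whose adjacent vertices are distinct, minus the *diagonal* sum over $n_1=n_2=n_3=n_4$. Let $\mathcal N_\Omega$ and $T_\Omega$ be the parts with
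$$|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2=\Omega.$$
The inner product of the two sides at any vertex is $\pm\Omega/2$.

**Lemma 5.** If $f=\sum a_\alpha\varphi_\alpha$ with $a$ bounded, then
$$\Big\|\mathcal N_0(f,f,f)-\kappa\sum F_\alpha(a)\varphi_\alpha\Big\|_2\lesssim N^{-1/3}.$$
If $\Omega\ne0$ and $f_1,f_2,f_3$ are thick, then $\|\mathcal N_\Omega(f_1,f_2,f_3)\|_2\lesssim N^{-1/3}$.

*Proof.* Write $n_j=N\alpha_j+\zeta(p_j)$. For $\Omega\ne0$, Lemma 4(c) leaves $O(N^\eta)$ choices of $(p_1-p_2,p_3-p_2)$. Each contributes $O(G(0)^2)$ in $L^2$. This proves the second claim.

Now let $\Omega=0$. The diagonal contributes $O(G(0)^2)$. By Lemma 4(a), the other terms are exactly those with
$$(\alpha_3-\alpha_2,\,p_3-p_2)=i\lambda(\alpha_1-\alpha_2,\,p_1-p_2)\ne0,\qquad\lambda\in\mathbb R.$$
Put $p=p_1-p_2+p_3$. By (A1) there are two cases.

* The $\alpha_j$ are three vertices of a square, and $\lambda=\pm1$ according to their order. Then $p=p_2+(1\pm i)q$, with $q=p_1-p_2$ arbitrary.
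* The $\alpha_j$ coincide. Then $p_1-p_2=lq$, $p_3-p_2=imq$ and $p=p_2+\gamma q$, for unique $\gamma=l+im\in\Gamma$ and $q\in\mathbb Z[i]^r\setminus\{0\}$. Moreover $|\gamma|\le|p_1-p_3|\le2R$.

In both cases $|p_1|^2+|p_3|^2=|p_2|^2+|p|^2$, so
$$G(p_1)G(p_2)G(p_3)=G(p)G(p_2)^2.$$
Dropping the restrictions $p_j\in P_1$ costs $O(N^{-90})$ in $\ell^1$. By Poisson summation, uniformly in $p$,
$$\sum_qG(p-\gamma q)^2=|\gamma|^{-2r}\big(1+O(e^{-cB})\big)\qquad\text{if }|\gamma|\le\sqrt B.$$
For every $\gamma$ this sum is $O(|\gamma|^{-2r}+B^{-2r})$. Hence, in the second case, the range $\sqrt B<|\gamma|\le2R$ and the omitted terms $q=0$ contribute $O(B^{1-r})$ in total.

Each square occurs in two orders, and $2|1+i|^{-2r}=\kappa$. So the coefficient indexed by $(\alpha,p)$ is $G(p)\big(\kappa F_\alpha(a)+O(B^{1-r})\big)$. Finally, $B^{1-r}\lesssim N^{-1/3}$, and the indices $p\notin P_1$ are negligible. ∎

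## 4. Interaction with an arbitrary field

The first estimate has no loss in $N$, which is needed for the final Gronwall argument.

**Lemma 6.** If $f$ is thick, then $\|e^{it\Delta}f\,e^{it\Delta}h\|_{L^2([0,2\pi]\times\mathbb T^2)}\lesssim\|h\|_2$.

*Proof.* We may assume that $\hat f$ is supported in one $S_\alpha$. Expand the square and apply Schur's test. It suffices to bound
$$\sum G(p)G(p')\quad\text{over }p,p'\in P_1\text{ with }\ \zeta(p'-p)\cdot(\zeta(p)-y)=0,$$
uniformly in $y$. The terms with $p=p'$ sum to at most $1$.

Otherwise write $p'-p=jq$, with $j\ge1$ and $q$ primitive in $\mathbb Z^{2r}$. For fixed $q$, Lemma 4(a) shows that any two possible values of $p$ differ by an integer multiple of $iq$. Since $|p|^2+|p'|^2\ge\frac12|p|^2+\frac14j^2|q|^2$, the sum is
$$\lesssim B^{-2r}\sum_{q\in\mathbb Z^{2r}\setminus\{0\}}(1+B/|q|)^2e^{-|q|^2/(8B^2)}\lesssim1.\qquad∎$$

The next lemma is our counterpart of [IP, Lemma 7.1].

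**Lemma 7.** There is $c_0\in(0,\frac12)$, depending only on $\Lambda$, with the following property. Suppose two arguments of $T_\Omega$ are thick, the others are $h$ and $h'$, and $\hat h$ is supported in $\{|n|\le c_0N\}$. Then, uniformly in $\Omega$,
$$|T_\Omega|\lesssim N^{-1+5\eta}\|h\|_2\|h'\|_2.$$

*Proof.* The diagonal vanishes, and all four vertices are $O(N)$. Let $n\in S_\alpha$ and $n'\in S_{\alpha'}$ be the thick vertices, and let $m$ be the vertex of $h$.

We claim that no parallelogram in the sum is a rectangle with side ratio in $[N^{-\eta/10},N^{\eta/10}]$. If $n,n'$ are opposite, then by (A2)
$$(n-m)\cdot(n'-m)=N^2(\alpha\cdot\alpha'+O(c_0))\ne0.$$
If they are adjacent, label them so that $m$ is adjacent to $n$. For $\alpha\ne\alpha'$,
$$(n'-n)\cdot(m-n)=N^2(\alpha\cdot(\alpha-\alpha')+O(c_0))\ne0.$$
For $\alpha=\alpha'$, we have $|n'-n|\le N^{1-\eta/2}$ while $|m-n|\gtrsim N$. This proves the claim.

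Now fix either of the non-thick vertices and call it $x$. In the opposite case, apply Lemma 4(c) to the sides $n-x$ and $n'-x$. In the adjacent case, apply it to the sides $n'-n$ and $x-n$, where $n$ is the thick neighbour of $x$. By the claim, only $O(N^\eta)$ pairs $(n,n')$ occur. Each has weight $O(G(0)^2)$, and Schur's test finishes the proof. ∎

**Lemma 8.** Suppose one argument of $T_\Omega$ is thick. Suppose the others, $h_1,h_2,h_3$, are localized at dyadic frequencies which in increasing order are $K\le K'\le K''\lesssim N^2$. Then, uniformly in $\Omega$,
$$|T_\Omega|\lesssim N^{O(\eta)}\Big[N^{-1/2}+\Big(\frac KN\Big)^{1/4}\frac{K'}N\Big]\prod\|h_j\|_2.$$

*Proof.* Replace all Fourier coefficients by their moduli. By symmetry, assume that the thick vertex is $n=n_4\in S_\alpha$. The diagonal contributes $O(G(0))\prod\|h_j\|_2$, which is acceptable. We omit it below.

Single out another vertex $x=n_j$. Let $Y_x$ be the set of lattice points $n$ with $|n-N\alpha|\le N/2$ that occur with $x$ in some parallelogram having distinct adjacent vertices, the given $\Omega$, and the given dyadic sizes. We take $\mathcal F$ in Lemma 4 to consist of all the sets $Y_x-N\alpha$, for all values of the parameters. Since $|x|\lesssim N^2$ and $|\Omega|\lesssim N^4$, there are fewer than $N^{10}$ of them.

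Summing over the two remaining vertices gives a space-time Fourier coefficient of a product of two free waves. By the Strichartz estimate (4) below, these coefficients have $\ell^2$ norm $\lesssim N^\eta\prod_{l\ne j}\|h_l\|_2$.

The index of the coefficient determines $(n-x,\,|n|^2-|x|^2)$ if $j=1,3$, and $(n+x,\,|n|^2+|x|^2)$ if $j=2$. It therefore confines $n$ to a line or a circle. By Lemma 4(b) and (D1), each index arises from $O(N^\eta)$ pairs $(n,x)$. Cauchy–Schwarz in $(n,x)$ and Lemma 4(b) give
$$\begin{aligned}|T_\Omega|&\lesssim N^{O(\eta)}G(0)\max_x\#(S_\alpha\cap Y_x)^{1/2}\prod\|h_l\|_2\\&\lesssim N^{O(\eta)}\big(N^{-1}+N^{-2}\max_x\#Y_x\big)^{1/2}\prod\|h_l\|_2.\end{aligned}$$

We show that each of the bounds
$$\#Y_x\lesssim N+N^2(K'/N)^3,\qquad \#Y_x\lesssim N^\eta\big(N+N^2(K/N)^{3/2}\big) \tag{3}$$
holds for a suitable choice of $j$. This suffices, because
$$\min\{(K/N)^{3/2},(K'/N)^3\}\le(K/N)^{1/2}(K'/N)^2.$$

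*First bound.* It is trivial unless $K'\ll N$. Let $x$ be the largest vertex, so that $|x|\approx N$. Then $n=\pm x+\xi$ with $|\xi|\lesssim K'$. The value of $\Omega$ confines $x\cdot\xi$ to an interval of length $O(K'^2)$. So $\xi$ lies in a rectangle with sides $O(K')$ and $O(K'^2/N)$, which contains $O(K'+K'^3/N)$ lattice points.

*Second bound.* It is trivial unless $K\ll N$. Let $m$ be the vertex of frequency $K$.

If $m$ is adjacent to $n$, take $x$ opposite to $m$. Each $m$ confines $n$ to a circle, so $\#Y_x\lesssim N^\eta K^2$.

If $m$ is opposite to $n$, take for $x$ the one of $n_1,n_3$ with the larger dyadic frequency. Then $|x|\gtrsim N$ and
$$(x-m)\cdot(n-x)=-\Omega/2.$$
Let $\pi_0,\pi_1,\dots$ be the $O(K^2)$ primitive directions of the vectors $x-m$, ordered by length. They lie in a sector of angle $O(K/N)$. The angles between $\pi_0,\dots,\pi_l$ are at least $|\pi_l|^{-2}$, so $|\pi_l|\gtrsim(lN/K)^{1/2}$.

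For each direction, $n$ lies on one of $O(N^\eta)$ lines: at most one for each divisor of $\Omega$, or a single line if $\Omega=0$. Hence
$$\#Y_x\lesssim N^\eta\sum_{0\le l\lesssim K^2}\Big(1+\frac N{|\pi_l|}\Big)\lesssim N^\eta\big(N+N^{1/2}K^{3/2}\big).\qquad∎$$

### Standard space-time tools

Let $\|u\|_{X^{\rho,b}}=\|e^{-it\Delta}u\|_{H^b_tH^\rho_x}$, with restriction norms on intervals. Extending each Fourier mode with least $H^b_t$ norm gives one extension that is optimal for all $\rho$. See [B1, BGT] for the following facts.

If $\hat f$ is supported in a disc of radius $K\ge1$ with any centre, then
$$\|e^{it\Delta}f\|_{L^4([0,2\pi]\times\mathbb T^2)}\lesssim_\varepsilon K^\varepsilon\|f\|_2. \tag{4}$$
Interpolation with the Sobolev bound $\|u\|_{L^4}\lesssim K^{1/2}\|u\|_{X^{0,1/4}}$ gives $\|u\|_{L^4}\lesssim K^{5\beta}\|u\|_{X^{0,b'}}$ for such Fourier supports. Decomposing into discs and using Hölder's inequality, one obtains
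$$\|\mathcal N(u_1,u_2,u_3)\|_{X^{0,-b'}}\lesssim K_{\rm med}^{20\beta}\prod\|u_j\|_{X^{0,b}} \tag{5}$$
for dyadically localized inputs with middle frequency $K_{\rm med}$.

For $t_0\in J$ and $|J|\le1$,
$$\|u\|_{X^{\rho,b}(J)}\lesssim\|u(t_0)\|_{H^\rho}+|J|^\beta\|(i\partial_t+\Delta)u\|_{X^{\rho,-b'}(J)}. \tag{6}$$

Finally, each $u\in X^{0,b}$ can be written as
$$u(t)=\int e^{it\tau}e^{it\Delta}f_\tau\,d\tau,\qquad \int\|f_\tau\|_2\,d\tau\lesssim\|u\|_{X^{0,b}}.$$
So Lemma 6 extends to $X^{0,b}$ without loss. This representation also gives the following principle.

**Transfer.** Suppose each argument of $T$ is either $\chi(t)e^{it\Delta}f$, with $f$ thick and $\chi$ bounded in $C^1$, or an $X^{0,b}$ function with frequencies $O(N^2)$. Then a bound for $T_\Omega$ that is uniform in $\Omega$ gives the same bound for $\int_IT\,dt$, $|I|\le1$, with $X^{0,b}$ norms in place of $L^2$ norms and an extra factor $\log N$. The same holds for the part with $\Omega\neq0$.

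Indeed, the time integral produces a weight $O(\langle\Omega+\tau\rangle^{-1})$, and only $|\Omega|\lesssim N^4$ occurs.

## 5. Proof of Theorem 2

By density we may assume that $u_0$ is a trigonometric polynomial. Put $\mu=N^{-s}$ and $t_*=\tau_*/(\kappa\mu^2)$. Define
$$v(t)=\mu\sum_\alpha a_\alpha(\kappa\mu^2t)\,e^{it\Delta}\varphi_\alpha,\qquad g=(i\partial_t+\Delta)v=\kappa\mu^3\sum_\alpha F_\alpha(a)\,e^{it\Delta}\varphi_\alpha.$$
For $0\le t\le t_*$,
$$\|v(t)\|_{H^s}^2=\sum|\alpha|^{2s}|a_\alpha(\kappa\mu^2t)|^2+o(1). \tag{7}$$
In particular $\|v(0)\|_{H^s}<\delta$ for large $N$.

Let $u$ be the smooth solution with datum $u_0+v(0)$. Suppose, for a contradiction, that $\|u(t)\|_{H^s}\le M$ for all $t\ge0$.

The function $U=e^{2it\|u\|_2^2}u$ solves $(i\partial_t+\Delta)U=\mathcal N(U,U,U)$. Set $w=U-v$. By (5), (6) and the assumed bound, on every interval $I=[t_0,t_1]\subset[0,t_*]$ of length at most one,
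$$\|U\|_{X^{s,b}(I)}+\|v\|_{X^{s,b}(I)}+\|w\|_{X^{s,b}(I)}\lesssim1. \tag{8}$$
Define the relative energy and two normalized quantities:
$$\mathcal E=\|\nabla w\|_2^2+\tfrac12\|U\|_4^4,\qquad D(t)=\frac{1+\mathcal E(t)}{(N\mu)^2},\qquad W=\frac{\|w\|_{X^{1,b}(I)}}{N\mu}.$$
Since $\|v(0)\|_\infty^2\lesssim N\mu^2$, we have $D(0)\lesssim N^{-1}$.

### Step 1. A local bound

We claim that
$$W\lesssim D(t_0)^{1/2}+N^{-\sigma}. \tag{9}$$
We estimate $(i\partial_t+\Delta)w=\mathcal N(U,U,U)-g$ in $X^{1,-b'}(J)$ for $J\subset I$. The term $g$ is $O(N\mu^3)$. In the cubic term, expand $U=v+w$ and decompose dyadically. There are three cases.

* *A factor $w$ has the highest frequency.* By (5) and (8), these terms sum to $O(\|w\|_{X^{1,b}(J)})$, because $20\beta<s$.
* *A factor $v$ has the highest frequency, and $K_{\rm med}\ge N^{1/2}$.* By (5) and (8), these terms sum to $O(N\mu N^{(20\beta-s)/2})=O(N\mu N^{-2s/5})$.
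* *There is one factor $v$, and two factors $w$ have frequency below $N^{1/2}$.* Test against a unit vector of $X^{0,b'}$ at frequency $\approx N$. Its part with modulation at most $N^4$ has $X^{0,b}$ norm $O(N^{12\beta})$, so Lemma 8 and transfer bound the pairing by $\mu N^{-1/2+12\beta+O(\eta)}$. The remaining part has $L^2_{t,x}$ norm $O(N^{-4b'})$, while the cubic term is $O(N\mu)$ in $L^2_{t,x}$ by Bernstein's inequality. So these terms sum to $O(N\mu N^{-1/4})$ in $X^{1,-b'}$.

By (6), with $t_J$ the left endpoint of $J$,
$$\|w\|_{X^{1,b}(J)}\lesssim\|w(t_J)\|_{H^1}+|J|^\beta\|w\|_{X^{1,b}(J)}+N^{1-\sigma}\mu.$$
Absorb the middle term by taking $|J|$ to be a small constant, and iterate over $O(1)$ subintervals. This proves (9).

### Step 2. The increment of the relative energy

We claim that
$$|D(t_1)-D(t_0)|\lesssim\mu^2\Big[N^{-\sigma}+W^2+N^{O(\eta)}\big(N^{2s-1/2}W+W^{2+\vartheta}\big)\Big]. \tag{10}$$
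Let $L=-\Delta$. The energy $\|\nabla U\|_2^2+\frac12\|U\|_4^4$ is conserved, and $\mathcal E$ equals this energy plus $\langle Lv,v\rangle-2\operatorname{Re}\langle U,Lv\rangle$. Therefore
$$-\tfrac12\mathcal E'=\operatorname{Im}\langle Lg,w\rangle+\operatorname{Im}T(U,U,U,Lv).$$
We expand in powers of $w$ and integrate over $I$.

*Degree zero.* Symmetrizing $\operatorname{Im}T_\Omega(v,v,v,Lv)$ over the four vertices produces a factor $\Omega$. So the term with $\Omega=0$ vanishes. By Lemma 5 and transfer, the others contribute $O(N^2\mu^4N^{-1/3}\log N)$.

*Degree one.* By the symmetries of $T$, these terms equal
$$\operatorname{Im}\big\langle Lg-2\mathcal N(v,v,Lv)+\mathcal N(v,Lv,v),\,w\big\rangle.$$
The resonance relation gives the exact identity
$$2\mathcal N_0(v,v,Lv)-\mathcal N_0(v,Lv,v)=L\mathcal N_0(v,v,v).$$
Thus the resonant part involves only $L(g-\mathcal N_0(v,v,v))$. The two parts of Lemma 5, transfer and (8) bound the total contribution by
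$$N^2\mu^3N^{-1/3}\log N\lesssim N^2\mu^4N^{-\sigma}.$$

*Degree two.* Split $w=w_{\rm lo}+w_{\rm hi}$ sharply at frequency $c_0N$. By Lemma 7, transfer and (8), the terms containing $w_{\rm lo}$ contribute
$$\lesssim N^2\mu^2N^{-1+O(\eta)}\lesssim N^2\mu^4N^{-\sigma}.$$
In the other terms, pair each $w_{\rm hi}$ with a thick factor and use Lemma 6. The inner-product terms in $T$ need only Cauchy–Schwarz. The contribution is
$$\lesssim N^2\mu^2\|w_{\rm hi}\|_{X^{0,b}}^2\lesssim N^2\mu^4W^2.$$

*Degree three.* Let $K\le K'\le K''$ be the dyadic frequencies of the three factors $w$. Necessarily $K''\gtrsim N$.

If $K''>N^2$, then $K'\approx K''$. Apply (5) with the highest factor as the dual function. These terms sum to $O(N^2\mu\,N^{20\beta-4}\|w\|_{X^{1,b}}^2)$, which is $O(N^2\mu^4W^2)$.

For $K''\le N^2$, use Lemma 8 and transfer. The highest factor has $X^{0,b}$ norm $O(\mu W)$, and $(K'/N)\|w_{K'}\|_{X^{0,b}}\lesssim\mu W$. Since $\frac14=(1-\vartheta)s+\vartheta$, interpolation with (8) gives
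$$(K/N)^{1/4}\|w_K\|_{X^{0,b}}\lesssim N^{-1/4}(N\mu W)^\vartheta=\mu W^\vartheta.$$
There are $O(\log^3N)$ dyadic triples. Their total contribution is
$$\lesssim N^{2+O(\eta)}\mu\,\big(N^{-1/2}\mu W+\mu^3W^{2+\vartheta}\big).$$

Dividing the four contributions by $(N\mu)^2$ proves (10).

### Step 3. Conclusion

Suppose $D(t_0)\le N^{-\sigma/2}$. Then (9) gives $W\lesssim N^{-\sigma/4}$. Since $\eta$ is small in terms of $s$, we have $N^{O(\eta)}W^\vartheta\lesssim1$. Since $2s-\frac12\le-2\sigma$, we also have $N^{O(\eta)+2s-1/2}W\lesssim N^{-\sigma}$. These are the two places where $s<1/4$ is essential.

Now (9) and (10) give
$$D(t_1)\le D(t_0)+C\mu^2\big(D(t_0)+N^{-\sigma}\big),$$
with $C$ independent of $N$ and $I$. The interval $[0,t_*]$ consists of $O(\mu^{-2})$ steps of length at most one, and $D(0)\lesssim N^{-1}$. By induction, for large $N$ the assumption $D\le N^{-\sigma/2}$ persists at every step, and
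$$D(t_*)\lesssim N^{-\sigma}.$$
Consequently
$$\|w_{\rm hi}(t_*)\|_{H^s}\lesssim N^{s-1}\|\nabla w(t_*)\|_2\le D(t_*)^{1/2}=o(1).$$
All frequencies of $v$ exceed $c_0N$. Hence, by (7) and Lemma 3,
$$\|u(t_*)\|_{H^s}\ge\|v(t_*)\|_{H^s}-o(1)>M$$
for large $N$. This contradiction proves Theorem 2, and with it Theorem 1. ∎

## References

[B1] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I*, Geom. Funct. Anal. 3 (1993).

[B2] J. Bourgain, *Problems in Hamiltonian PDE's*, Geom. Funct. Anal., Special Volume (2000).

[BGT] N. Burq, P. Gérard, N. Tzvetkov, *Bilinear eigenfunction estimates and the nonlinear Schrödinger equation on surfaces*, Invent. Math. 159 (2005).

[C] X. Chen, *Infinite cascades for the defocusing cubic nonlinear Schrödinger equation on the square torus*, arXiv:2611.24906.

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).

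[FGH] E. Faou, P. Germain, Z. Hani, *The weakly nonlinear large-box limit of the 2D cubic nonlinear Schrödinger equation*, J. Amer. Math. Soc. 29 (2016).

[GG] P. Gérard, S. Grellier, *The cubic Szegő equation and Hankel operators*, Astérisque 389 (2017).

[GHHMP] M. Guardia, Z. Hani, E. Haus, A. Maspero, M. Procesi, *Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for the 2D cubic NLS equation*, J. Eur. Math. Soc. 25 (2023).

[GK] M. Guardia, V. Kaloshin, *Growth of Sobolev norms in the cubic defocusing nonlinear Schrödinger equation*, J. Eur. Math. Soc. 17 (2015).

[H] Z. Hani, *Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schrödinger equations*, Arch. Ration. Mech. Anal. 211 (2014).

[HK] S. Herr, B. Kwak, *Global well-posedness of the cubic nonlinear Schrödinger equation on $\mathbb T^2$*, arXiv:2502.17073.

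[IP] A. D. Ionescu, B. Pausader, *The energy-critical defocusing NLS on $\mathbb T^3$*, Duke Math. J. 161 (2012).

[KP] N. Katz, N. Pavlović, *Finite time blow-up for a dyadic model of the Euler equations*, Trans. Amer. Math. Soc. 357 (2005).
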